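\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\mathfrak p}\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\HH}{\mathrm H}\newcommand{\Nm}{\mathrm N}\newcommand{\PR}{\mathsf P}
\newcommand{\rs}{\mathrm{rs}}\newcommand{\ur}{\mathrm{ur}}\newcommand{\one}{\mathbf 1}
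\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\Avg}{Avg}

\title{The Poonen--Rains Distribution in ADE Families of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Laga showed that in the family of curves over $\Q$ attached to a simply laced Dynkin diagram, the $2$-Selmer group of the Jacobian has average size at most $3\cdot2^{m-1}$, where $m$ is the number of marked points. We pass from the first moment to the whole distribution. For each of these families and over every number field, we show that after almost any quadratic twist the $2$-Selmer rank, taken modulo the classes of the marked points, follows the law of Poonen and Rains up to an arbitrarily small error. For every twist, including the trivial one, the first moment is exactly the predicted one. Over a cofinal set of number fields, unramified twists suffice for the distribution, and for odd hyperelliptic curves of any genus no twist is then needed.

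The proof combines an equidistribution theorem for cohomology classes, obtained by counting orbits on all pure inner forms of a Vinberg representation, with a random walk on local conditions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Poonen and Rains \cite{PR12} predict that in a sufficiently general family of Jacobians the $2$-Selmer rank, after removal of the classes that exist for geometric reasons, equals $j$ with probability
\[
\PR(j)=\prod_{i\ge0}(1+2^{-i})^{-1}\prod_{i=1}^{j}\frac{2}{2^i-1}.
\]
This law satisfies $\sum_j2^j\PR(j)=3$. Over number fields there are two kinds of evidence for it. Orbit counting treats large families ordered by height, but as a rule it sees only the first moment. Twisting methods see the whole distribution, but they treat the twists of one abelian variety at a time.

A very general result of the first kind is the main theorem of Laga \cite[Theorem 1.3]{Lag}, which builds on work of Thorne \cite{Tho13}. It bounds the first moment from above by the predicted value for all the families over $\Q$ that deform a simple curve singularity. We compute this moment exactly, over any number field and with arbitrary local conditions. We then show that this information determines the whole distribution for almost all quadratic twists of the family.

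\subsection{Statement of results}

Fix a Dynkin diagram $\mathsf D\neq A_1$ of type $A$, $D$ or $E$ and of rank $r$. Let $C\to B=\Spec\Q[p_{d_1},\dots,p_{d_r}]$ be the corresponding family of curves \cite[Table 1]{Lag}, of genus $g$ and with $m$ marked points. Thus $m=1$ for $A_{2g},E_6,E_8$, $m=3$ for $D_{2g+2}$, and $m=2$ otherwise. Type $A_{2g}$ is the family $y^2=x^{2g+1}+p_2x^{2g-1}+\dots+p_{2g+1}$. Types $E_6$ and $E_7$ consist of plane quartics, and type $E_8$ of trigonal curves of genus $4$. The group $\mathbb G_m$ acts on $B$ with weights $d_1,\dots,d_r$. Let $\Delta$ be the discriminant, $B^{\rs}$ the locus $\Delta\ne0$, and $J_b$ the Jacobian of $C_b$.

Let $F$ be a number field. Choose a bounded set $\cK_\infty\subset B(F\otimes\R)$ of positive measure whose boundary has measure zero. For each prime $\p$ choose a nonempty compact open set $\cK_\p\subset B(F_\p)$, in such a way that for almost all $\p$
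\begin{equation}\label{eq:large}
\{b\in B(\OO_\p)\mid\ord_\p\Delta(b)\le1\}\subset\cK_\p\subset B(\OO_\p).
\end{equation}
We call the collection of finite sets
\[
\cF(X)=\{b\in B^{\rs}(F)\mid b\in X\cdot\cK_\infty,\ b\in\cK_\p\text{ for all }\p\}\qquad(X>0)
\]
a \emph{large family}. The families of \cite{Lag}, which consist of the $b\in\Z^r$ of height less than $X$ that satisfy finitely many congruence conditions, are examples. So is the family of curves with square-free discriminant away from a suitable finite set of primes.

Let $\chi$ be a quadratic character of $F$, possibly trivial. The twist $J_b^\chi$ has the same $2$-torsion as $J_b$, so $\Sel_2J_b^\chi\subset\HH^1(F,J_b[2])$. The differences of the marked points generate a subgroup $\cM_b\subset\HH^1(F,J_b[2])$ of \emph{marked} classes, which is zero if $m=1$. Put
\[
s(b,\chi)=\dim_{\F_2}\frac{\Sel_2J_b^\chi}{\cM_b\cap\Sel_2J_b^\chi},\qquad
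\PR_X^\chi(j)=\frac{\#\{b\in\cF(X)\mid s(b,\chi)=j\}}{\#\cF(X)}.
\]
Let $\cX(D)$ be the set of quadratic characters whose conductor has norm at most $D$, and let $\|\cdot\|$ be the $\ell^1$-norm. Our main theorem is the following.

\begin{theorem}\label{thm:dist}
For every $\mathsf D$, every number field $F$ and every large family,
\[
\lim_{D\to\infty}\ \limsup_{X\to\infty}\ \Avg_{\chi\in\cX(D)}\|\PR_X^\chi-\PR\|=0 .
\]
\end{theorem}

The norm is inside the average, so this is a statement about individual twists of the family, and the height tends to infinity first. For the first moment no twist has to be excluded.

\begin{theorem}\label{thm:mean}
For every $\mathsf D$, every number field $F$, every large family and every $\chi$,
\[
\lim_{X\to\infty}\Avg_{b\in\cF(X)}2^{s(b,\chi)}=3 .
\]
Moreover, the average size of $\Sel_2J_b$ exists and equals $3\cdot2^{m-1}$.
\end{theorem}

Theorem \ref{thm:mean} makes $s(b,\chi)$ uniformly integrable, and the mean of $\PR$ is $\sum_{i\ge0}(2^i+1)^{-1}$ by \cite[Proposition 2.6]{PR12}. This gives the following corollary. The first moment alone gives the bound $3/2$ for the average rank, and it does not produce any Jacobian of rank $0$.

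\begin{corollary}
Let $\mathsf D$ be $A_{2g}$, $E_6$ or $E_8$, and let $(b,\chi)$ range over $\cF(X)\times\cX(D)$. If $D$ is large and $X$ is large in terms of $D$, then the average rank of $J_b^\chi(F)$ is less than $1.265$, and more than $20.9\%$ of these groups are finite.
\end{corollary}

Over suitable fields the twists can be confined to the finite group $\Gamma_F$ of everywhere unramified quadratic characters. In type $A_{2g}$ this group permutes the curves and preserves their height, whose definition is recalled in \S\ref{ss:unram}.

\begin{theorem}\label{thm:tower}
Fix $\mathsf D$ and $\varepsilon>0$. Every number field has a finite extension $F$ with the following properties.
\begin{enumerate}
\item If $\cK_\p=B(\OO_\p)$ for all $\p$, then $\limsup_{X\to\infty}\|\Avg_{\chi\in\Gamma_F}\PR_X^\chi-\PR\|<\varepsilon$.
\item Suppose that $\mathsf D=A_{2g}$. For all large $X$, the distribution of $\dim\Sel_2J$ over all isomorphism classes of odd hyperelliptic curves over $F$ of genus $g$ and height less than $X$ is within $\varepsilon$ of $\PR$.
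\end{enumerate}
\end{theorem}

One would like to know that $\PR^\chi_X\to\PR$ for each fixed $F$ and $\chi$. We do not prove this, and as far as we know it is open even for elliptic curves over $\Q$. Our argument needs a supply of local conditions to average over, and it cannot rule out that a given one is exceptional. The small set of exceptional characters in Theorem \ref{thm:dist} may depend on $X$.

\subsection{Relation to other works}

The exact first moment for elliptic curves over $\Q$ is due to Bhargava and Shankar \cite{BS}, and Bhargava, Shankar and Swaminathan \cite{BSS} bounded the second moment. For the ADE families of genus at least $2$ over number fields, the results in the literature are upper bounds for the first moment. They begin with Bhargava and Gross \cite{BG}; see \cite[\S1.3]{Lag} for the cases known before Laga's theorem. Oller extended that theorem to families defined by infinitely many congruence conditions \cite{Oll23}, and found the density of square-free discriminants over number fields \cite{Oll25}. Bhargava, Shankar and Wang \cite{BSW} proved the upper bound for monic hyperelliptic curves over global fields of characteristic not $2$. Our Theorem \ref{thm:equi} is a descendant of the equidistribution statement in \cite[\S12]{BG}.

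For twists of a fixed abelian variety, the law $\PR$ was obtained under various hypotheses by Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD}, Kane \cite{Kan}, Klagsbrun, Mazur and Rubin \cite{KMR}, Smith \cite{Smi}, and Bartel and Morgan \cite{BM}. There the conductor of the twist tends to infinity while the variety stays fixed. In Theorem \ref{thm:dist} the limits are taken in the opposite order, so the Chebotarev theorem is not available for the fields cut out by Selmer classes. Theorem \ref{thm:tower} may be compared with the limit over large constant fields studied by Feng, Landesman and Rains \cite{FLR}.

\subsection{Method of proof}

Every class in $\HH^1(F,J_b[2])$ is an orbit on a pure inner form of Thorne's representation $(G,V)$, as in \cite{BGW}. We count these orbits by an adelic form of Bhargava's averaging method. The cusp estimates used in \cite{Lag} are case-by-case calculations for split groups, so we give an argument with $\mathfrak{sl}_2$-triples that applies to all the forms.

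An exact count requires a bound for the curves whose discriminant is divisible by the square of a large prime. We follow Bhargava's idea \cite{Bha} of trading divisibility for reasons modulo $\p^2$ for divisibility for reasons modulo $\p$. The trade is made by adding a global cohomology class, whose existence follows from Poitou--Tate duality. The model for this step is Hecke's theorem that the different is a square in the class group.

Finally, a minimal change in one local condition moves the Selmer rank by $\pm1$, a principle used by Mazur and Rubin \cite{MR}. The rank goes up exactly when a certain linear functional vanishes on the Selmer group. Equidistribution and Parseval's identity show that this happens with probability close to $2^{-s}$, provided only that the change is hard to guess. This leads to the Markov chain of \cite{SD,KMR}, whose stationary law is $\PR$.

\subsection{Organisation}

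Section \ref{s:back} collects the results that we quote. Section \ref{s:gon} counts orbits, and Section \ref{s:tail} bounds the contribution of large square factors of the discriminant. Section \ref{s:mean} proves equidistribution and Theorem \ref{thm:mean}. Section \ref{s:dist} proves Theorems \ref{thm:dist} and \ref{thm:tower}.

\subsection{Notation}

We write $n=[F:\Q]$, $\nu=n\dim V$, and $\A$ for the adeles of $F$. A real number $X\ge2$ acts on adelic points through their archimedean components. For a finite set $S$ of places containing the archimedean ones, $\cK_S=\cK_\infty\times\prod_{\p\in S}\cK_\p$. The set $S_0$ consists of the archimedean places, the primes at which \eqref{eq:large} fails, and the primes dividing the integer $N$ of \S\ref{ss:rep}. The letter $S$ always denotes a finite set of places containing $S_0$. We put
\[
T(b)=\{\p\notin S_0\mid\ord_\p\Delta(b)\ge2\}.
\]

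\section{Background}\label{s:back}

\subsection{The Vinberg representation}\label{ss:rep}

Let $\h$ be the split simple Lie algebra of type $\mathsf D$ over $\Q$, with split Cartan subalgebra $\mathfrak t$ and Weyl group $W$. Let $\h=\g\oplus V$ be the grading by the involution $\theta$ of \cite[\S3.1]{Lag}, and let $G$ be the connected group with Lie algebra $\g$ defined there. The base $B$ is the invariant-theoretic quotient of each of $V$, $\h$ and $\mathfrak t$. We write $\pi$ for the quotient maps, and $\kappa\colon B\to V$ for the Kostant section fixed in \cite{Lag}. On $\mathfrak t$, the polynomial $\Delta$ is the product of the roots.

Let $B^1\subset B$ be the complement of the singular locus of $\{\Delta=0\}$. Let $V^\circ\subset V$ be the open set of regular elements lying above $B^1$. We use the following facts, in which $k$ is any field of characteristic zero.

\begin{itemize}
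\item[(V1)] The group $G$ is split semisimple, its fundamental group $\mu$ has order $2^m$, and $\dim V=\dim G+r=\sum d_i$. The polynomial $\Delta$ is geometrically irreducible. Vectors with $\Delta\neq0$ are regular semisimple and stable. Every semisimple vector lies in a Cartan subspace $\mathfrak c\subset V$. Such a subspace is a Cartan subalgebra of $\h$, and $N_G(\mathfrak c)$ induces its full Weyl group. The invariant volume form $\omega_G$ can be scaled so that $\omega_V$ pulls back to $\omega_G\wedge\pi^*\omega_B$ on every $G\times\mathfrak c$. See \cite[Propositions 2.5, 2.11, 3.7, 8.2; Lemmas 4.2, 8.1, 8.4]{Lag}.

\item[(V2)] For $b\in B^{\rs}(k)$, the fibre $V_b$ is homogeneous under $G$, and the stabiliser $Z_b$ of $\kappa_b$ is isomorphic to $J_b[2]$. It is the twist by the $W$-torsor $\mathfrak t_b$ of a quotient $N_L$ of the root lattice modulo $2$, and the Weil pairing is induced by the pairing on the root lattice. Some element of $W$ fixes no nonzero vector of $N_L$. See \cite[Propositions 3.21--3.23]{Lag}.

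\item[(V3)] The regular nilpotent locus of $V$ is a disjoint union of $2^{m-1}$ trivial $G$-torsors. The orbits of the associated Kostant sections correspond to the marked classes in $\HH^1(k,Z_b)$. The marked classes form the image of the connecting map $\F_2^{m-1}\to\HH^1(k,Z_b)$ given by a fixed extension of the trivial $W$-module $\F_2^{m-1}$ by $N_L$. This extension has no nonzero $W$-invariants. See \cite[Corollary 3.4; Propositions 3.8, 3.23; Proposition 6.10 and its proof]{Lag}.

\item[(V4)] There is an even integer $N$ such that these objects extend over $\Z[1/N]$ and the map $G\times B^1\to V^\circ$ given by $\kappa$ is \'etale and surjective. Let $\p\nmid N$ and $b\in B(\OO_\p)$. Call $b$ \emph{nodal} at $\p$ if its reduction lies in $B^1\setminus B^{\rs}$. In that case the reduced curve is geometrically integral with one node, and a lift of the reduction of $b$ to $\mathfrak t$ is killed by exactly one pair of roots. If $\ord_\p\Delta(b)\le1$, then $C_b$ is regular, the N\'eron model of $J_b$ has connected fibres, and $V_b(\OO_\p)=V_b^\circ(\OO_\p)$. Under the same hypothesis, the $G(\OO_\p)$-orbits on $V_b(\OO_\p)$ correspond bijectively to $J_b(F_\p)/2J_b(F_\p)$, and their stabilisers in $G(F_\p)$ lie in $G(\OO_\p)$. See \cite[\S7.2; Lemma 7.16; Theorem 7.17 and its proof]{Lag}.

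\item[(V5)] The inverse image of $Z_b$ in the simply connected cover of $G$ is a central extension by $\mu$. Its commutator takes values in a subgroup $\mu_2\subset\mu$ and is the pairing of (V2). See Kaletha's appendix to \cite{Tho16}.
\end{itemize}
We may enlarge $N$, in a way that depends only on $\mathsf D$.

Call $b\in B^{\rs}(F)$ \emph{generic} if the torsor $\mathfrak t_b$ has Galois group $W$. Then $Z_b(F)=0$ and $\cM_b=\F_2^{m-1}$. If $\p\nmid N$ and $b\in B(\OO_\p)$ has unit discriminant, we say that $\p$ is \emph{good} for $b$, and we call the Frobenius class of $\mathfrak t_b$ in $W$ its \emph{type}. By (V2) and (V3), the type determines $\#Z_b(F_\p)$ and also which marked classes vanish at $\p$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The polynomial $\Delta$ is geometrically irreducible on $V$, and $V\setminus V^\circ$ has codimension at least $2$.
\item There are types with $\#Z_b(F_\p)=1$ and types with $\#Z_b(F_\p)=2$.
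\item If $\Nm\p$ is large, each type occurs for a proportion at least $1/(2\#W)$ of $B(\OO_\p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is connected and semisimple, the factors of $\Delta$ on $V$ are invariants, so there is only one. The set $V\setminus V^\circ$ is a closed subset of $\{\Delta=0\}$ that misses $\kappa(B^1\setminus B^{\rs})$. This proves Part 1. Multiplying $w\in W$ by a reflection changes $\dim N_L^w$ by at most $1$. This dimension takes the values $0$ and $2g$, so it takes the value $1$. Part 3 is the Chebotarev theorem over finite fields for the geometrically connected cover $\mathfrak t^{\rs}\to B^{\rs}$.
\end{proof}

\subsection{Pure inner forms}\label{ss:inner}

Twisting by $\xi\in\HH^1(k,G)$ gives a pair $(G_\xi,V_\xi)$ with a map $\pi\colon V_\xi\to B$. For $b\in B^{\rs}(k)$, the $G_\xi(k)$-orbits on $V_{\xi,b}(k)$ correspond bijectively to the fibre over $\xi$ of $\HH^1(k,Z_b)\to\HH^1(k,G)$, and all stabilisers are identified with $Z_b$ \cite{BGW}. We can therefore speak of the \emph{class} of a vector with $\Delta\ne0$. We call $x\in V_\xi(F)$ \emph{irreducible} if $\Delta(x)\ne0$ and its class is not marked.

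The group $\mu$ is a product of groups $\mu_a$, so $\HH^2(F,\mu)$ satisfies the Hasse principle. By the Hasse principle for simply connected groups and the value $1$ of their Tamagawa numbers, it follows that $\HH^1(F,G)\to\prod_v\HH^1(F_v,G)$ is injective and that every $G_\xi$ has Tamagawa number $\#\mu=2^m$; see \cite{San,Kot}. In particular, only finitely many $\xi$ are trivial outside a given $S$. Where $\xi$ is locally trivial we identify $(G_\xi,V_\xi)$ with $(G,V)$, and we do so integrally at almost all primes.

\subsection{Local conditions}

Let $U_v^\chi\subset\HH^1(F_v,Z_b)$ be the Kummer image of $J_b^\chi(F_v)$, and let $U_v$ be that of $J_b(F_v)$. The theta group of the pullback of the Poincar\'e bundle along the principal polarisation defines quadratic forms $q_v\colon\HH^1(F_v,Z_b)\to\Q/\Z$. The bilinear form of $q_v$ is the Tate pairing $\langle\ ,\ \rangle$, and $\sum_vq_v$ vanishes on global classes. A subgroup is \emph{Lagrangian} if it is its own annihilator and the quadratic form vanishes on it. The group $U_v$ is Lagrangian \cite[\S4]{PR12}. So is every $U_v^\chi$, because $q_v$ is unchanged by twisting \cite[Lemma 10.6]{Mor}.

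\begin{lemma}\label{lem:local}
Let $\p\nmid N$, let $b\in B(\OO_\p)$, and let $\chi$ be a quadratic character of $F_\p$.
\begin{enumerate}
\item If $\ord_\p\Delta(b)\le1$ and $\chi$ is unramified, then $U_\p^\chi=U_\p=\HH^1_{\ur}(F_\p,Z_b)$.
\item If $\ord_\p\Delta(b)=0$ and $\chi$ is ramified, then $U_\p\cap U_\p^\chi=0$.
\item If $b$ is nodal, $\ord_\p\Delta(b)=2$, and $\chi$ is unramified and nontrivial, then $U_\p\cap U_\p^\chi$ has index $2$ in $U_\p$ and contains the marked classes.
\end{enumerate}
\end{lemma}
\begin{proof}
For nontrivial $\chi$, the group $U_\p\cap U_\p^\chi$ is the Kummer image of the norms from the quadratic extension cut out by $\chi$ \cite[Lemma 4.1]{HS}. Part 2 is \cite[Lemma 4.3]{HS}. A point on the identity component of the N\'eron model has unramified Kummer class, and by Lang's theorem it is a norm from the unramified quadratic extension. Since $U_\p$ and $\HH^1_\ur$ both have order $\#Z_b(F_\p)$, Part 1 follows from (V4).

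Near a node, the family $C\to B$ is \'etale locally of the form $xy=\delta$, where $\delta$ is a unit times a power of $\Delta$. The exponent is $1$, by the regularity statement in (V4). So in Part 3 the node has thickness $2$ and the component group is $\Z/2\Z$. The norms are therefore exactly the points of the identity component. These form a subgroup of index $2$. It contains the differences of the marked points, because those are smooth sections of a model with irreducible fibres.
\end{proof}

Put $\cH_S=\bigoplus_{v\in S}\HH^1(F_v,Z_b)$, with quadratic form $q=\sum_{v\in S}q_v$, and put $U_S^\chi=\bigoplus_{v\in S}U_v^\chi$. We have $\#U_v=|2|_v^{-g}\#Z_b(F_v)$. So every self-annihilating subgroup of $\cH_S$ has order
\[
z_S=\prod_{v\in S}\#Z_b(F_v).
\]
Let $R_{b,S}\subset\HH^1(F,Z_b)$ be the group of classes that are unramified outside $S$. At an odd prime, $\HH^1_\ur$ is its own annihilator even when $Z_b$ is ramified. By Poitou--Tate duality, the image of $R_{b,S}$ in $\cH_S$ is therefore its own annihilator, and has order $z_S$. If $b$ is integral outside $S$ and $T(b)\subset S$, this image is Lagrangian, by Lemma \ref{lem:local} and reciprocity.

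\section{Geometry-of-numbers}\label{s:gon}

Throughout this section we fix $\xi\in\HH^1(F,G)$.

\subsection{Cutting off the cusp}

Let $\mathfrak a$ be the real vector space spanned by the cocharacters of a maximal $F$-split torus of $G_\xi$. Let $\beta$ and $a$ run through the weights of this torus on $\g_\xi$ and on $V_\xi$ respectively, with multiplicity. Write $t_+=\max(t,0)$, and for $\lambda\in\mathfrak a$ put
\[
E(\lambda)=\sum_\beta\beta(\lambda)_+-\sum_a(a(\lambda)-1)_+ .
\]
For $x\in V_\xi(F)$, let $\Pi_x$ be the set of $\lambda$ such that $a(\lambda)\le1$ for every weight $a$ occurring in $x$.

\begin{proposition}\label{prop:cusp}
There is a constant $c>0$ such that $E(\lambda)\ge c|\lambda|$ for every irreducible $x$ and every $\lambda\in\Pi_x$.
\end{proposition}
\begin{proof}
There are finitely many sets $\Pi_x$. Each is a rational polytope, which is compact because $x$ is stable. The hyperplanes $\beta=0$ and $a=1$ cut it into rational polytopes on which $E$ is affine, and $E(0)=0$. So it suffices to show that $E(\lambda)>0$ for nonzero rational $\lambda\in\Pi_x$. We drop $\xi$ from the notation, view $\lambda$ as an element of $\g$, and write $\g_t$, $V_t$ for the eigenspaces of $\ad\lambda$. The Killing form pairs the eigenvalue $t$ perfectly with $-t$.

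\emph{Step 1: $E(\lambda)\ge0$.} We have
\[
E(\lambda)=\int_0^\infty\bigl(\dim\g_{<-t}-\dim V_{<-t-1}\bigr)\,dt .
\]
For $t\ge0$, the map $\ad x\colon V_{<-t-1}\to\g_{<-t}$ is injective. Indeed, its source consists of nilpotent elements, while the centraliser of $x$ consists of semisimple elements. Hence $E(\lambda)\ge0$.

Suppose from now on that $E(\lambda)=0$. Then all these maps are bijective. Let $e$ be the component of $x$ in $V_1$. Passing to graded pieces and transposing, we find that $\ad e\colon\g_t\to V_{t+1}$ is bijective for every $t>0$. So
\begin{equation}\label{eq:cent}
\mathfrak z_\g(e)\subset\g_{\le0}.
\end{equation}
Since $\g$ is semisimple we have $\g_{>0}\ne0$, and hence $e\ne0$. By the graded Jacobson--Morozov theorem there is an $\mathfrak{sl}_2$-triple $(e,h,e')$ with $h\in\g_0$ and $e'\in V_{-1}$. The element $z=\lambda-h/2$ of $\g$ centralises the triple, and $\ad z$ is diagonalisable with rational eigenvalues.

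Decompose $\h$ into $\theta$-stable irreducible $\mathfrak{sl}_2$-modules on which $z$ acts by a scalar, and call these modules strings. A string has a dimension $\ell$, a sign $\epsilon$ by which $\theta$ acts on its highest vector, and a $z$-eigenvalue $\zeta$. By duality, $(\ell,(-1)^{\ell-1}\epsilon,-\zeta)$ also occurs. By \eqref{eq:cent}, $\epsilon=1$ implies $(\ell-1)/2+\zeta\le0$. Applying this to a string and to its dual, we obtain:
\begin{itemize}
\item[(a)] if $\ell$ is even, then $\epsilon\zeta<0$;
\item[(b)] if $\ell$ is odd and $\ell>1$, then $\epsilon=-1$.
\end{itemize}

\emph{Step 2: every string has odd dimension.} In this step and the next we work over $\bar F$. Let $X_\alpha$ be root vectors for a Cartan subspace $\mathfrak c$. The involution $\theta$ sends the root $\alpha$ to $-\alpha$, and the elements $k_\alpha=X_\alpha+\theta X_\alpha$ with $\alpha>0$ form a basis of $\g$. The trace of $\theta\circ\ad X_\alpha\circ\ad X_{\alpha'}$ on $\h$ vanishes unless $(\alpha+\alpha')/2$ is zero or a root, which forces $\alpha'=\pm\alpha$. So the form $\tr(\theta\circ\ad(\cdot)\circ\ad(\cdot))$ on $\g$ is diagonal in the basis $k_\alpha$, as is the Killing form of $\h$. Both forms are $G$-invariant, and $N_G(\mathfrak c)$ permutes the lines spanned by the $k_\alpha$ transitively. The first form is therefore a multiple of the second.

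The elements $z$ and $h=[e,e']$ are orthogonal for the Killing form, so $\tr(\theta\circ\ad z\circ\ad h)=0$. A string contributes $0$ to this trace if $\ell$ is odd, and $\ell\epsilon\zeta$ if $\ell$ is even. By (a), there are no strings of even dimension.

\emph{Step 3: $e$ is regular.} (At this point the triple is magical in the sense of \cite{BCGGO}. We do not need their classification.) Let $\mathfrak r$ be the centraliser of the triple in $\h$. An element of $\mathfrak r\cap V$ sends highest vectors to highest vectors of the same $h$-weight and the opposite sign. By (b), it commutes with every nontrivial string. The sum of the nontrivial strings is stable under $\mathfrak r$, so the subalgebra that it generates is an ideal, hence all of $\h$. Thus $\mathfrak r\cap V=0$.

The element $y=e+e'\in V$ is semisimple. Its kernel on a string is a line, on which $\theta$ acts by $\epsilon$. By (b), $\mathfrak z_\g(y)\subset\mathfrak r$. Choose a Cartan subspace $\mathfrak c$ containing $y$, and suppose that $\alpha(y)=0$ for some root $\alpha$. Then $k_\alpha\in\mathfrak r$.

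Let $\mathfrak s$ be the copy of $\mathfrak{sl}_2$ attached to $\alpha$. Because $\h$ is simply laced, the $(\pm2)$-eigenspaces of $\ad y$ are sums of trivial and two-dimensional $\mathfrak s$-modules. The element $k_\alpha$ acts invertibly on the two-dimensional ones. So a vector in these eigenspaces that is killed by $k_\alpha$ is killed by $\mathfrak s$. The triple has the same span as $y$ together with two such vectors. Hence $\alpha^\vee\in\mathfrak r\cap V$, a contradiction.

So $y$ is regular. There are then exactly $r$ strings, which means that $e$ is regular. Moreover $z\in\mathfrak z_\g(y)=0$.

\emph{Step 4: conclusion.} Since $V_\xi(F)$ contains a regular nilpotent element, $\xi$ is trivial by (V3). The eigenvalues of $\lambda=h/2$ are integers, so $x\in e+V_{\le0}$. For $j\ge0$ we have $V_{-j}=[e,\g_{-j-1}]\oplus\mathfrak z_V(e')_{-j}$. Conjugating successively by elements of $\exp(\g_{-1}),\exp(\g_{-2}),\dots$ therefore moves $x$ into the Kostant section $e+\mathfrak z_V(e')$. By (V3) the class of $x$ is marked, contrary to our hypothesis.
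\end{proof}

\subsection{Sieving in boxes}

\begin{lemma}\label{lem:sieve}
Let $\Lambda$ be an $\OO_F$-lattice in $V_\xi(F)$ or in $B(F)$, with a fixed $\Z$-basis. Consider the points $x\in\Lambda$ in a box centred at $0$ whose sides lie between $X^{1/2}$ and a fixed power of $X$. Let $A\ge1$.
\begin{enumerate}
\item On the points with $\Delta(x)\ne0$, the function $A^{\#T(x)}$ is $O_\varepsilon(X^\varepsilon)$ and has bounded average.
\item The proportion of points that lie in a given thin set tends to $0$ as $X\to\infty$.
\item Let $Y$ be a closed subvariety of codimension at least $2$. The upper limit as $X\to\infty$ of the proportion of points that reduce into $Y$ modulo some prime of norm greater than $M$ tends to $0$ as $M\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
For Part 1 we use a device of van der Corput, and we may ignore any finite set of primes. The product of the primes in $T(x)$ has norm $X^{O(1)}$, which gives the first bound. It also gives a constant $k$ such that the product of the $\lfloor\#T(x)/k\rfloor$ smallest of these primes has norm at most $X^{1/4}$. Hence
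\[
A^{\#T(x)}\le A^k\sum_{\mathfrak q}A^{k\omega(\mathfrak q)},
\]
where $\mathfrak q$ runs over the square-free ideals of norm at most $X^{1/4}$ with $\mathfrak q^2\mid\Delta(x)$, and $\omega$ counts prime factors. The condition $\mathfrak q^2\mid\Delta(x)$ is periodic modulo the integer $(\Nm\mathfrak q)^2\le X^{1/2}$. Since $\Delta$ is a square-free polynomial, it holds for a proportion $\ll O(1)^{\omega(\mathfrak q)}(\Nm\mathfrak q)^{-2}$ of the box. The resulting sum over $\mathfrak q$ converges.

Part 2 holds because a thin set omits a fixed positive proportion of the residue classes modulo each of infinitely many primes \cite[Chapter 13]{Ser}. Part 3 is Ekedahl's sieve in the form \cite[Lemma 5.1]{Poo}, applied after restriction of scalars to $\Q$.
\end{proof}

\subsection{Counting orbits}

Choose Haar measures on the $F_v$ so that every $\OO_\p$ and $\A/F$ have volume $1$. The volume forms of (V1) then give local measures whose products are the Tamagawa measures. Let $\one_\p$ and $\one_\p^\circ$ be the indicator functions of $V(\OO_\p)$ and $V^\circ(\OO_\p)$, each divided by $\vol G(\OO_\p)$. The product of these volumes converges absolutely.

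We consider functions $f=f_S\prod_{\p\notin S}f_\p$ on $V_\xi(\A)$ of the following kind. The factor $f_S\ge0$ is bounded, compactly supported and continuous almost everywhere. Either $f_\p=\one_\p$ for all $\p\notin S$, or $f_\p=\one^\circ_\p$ for all $\p\notin S$. Put
\[
\mathcal N(f,X)=\int_{G_\xi(F)\backslash G_\xi(\A)}\ \sum_{x\in V_\xi(F)\text{ irreducible}}f(X^{-1}\gamma^{-1}x)\,d\gamma .
\]

\begin{theorem}\label{thm:count}
\begin{enumerate}
\item We have $\mathcal N(f,X)=(2^m\int f+o(1))X^\nu$. The terms with $\pi(x)$ not generic contribute $o(X^\nu)$.
\item Let $\varepsilon>0$ and let $M$ be large. For large $X$, the terms with $\gamma_\p^{-1}x\notin V^\circ(\OO_\p)$ for some $\p$ of norm greater than $M$ contribute at most $\varepsilon X^\nu$.
\item If each term is weighted by $A^{\#T(\pi(x))}$, the total is $O_A(X^\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $\lambda\in\mathfrak a$, let $e^\lambda\in G_\xi(F\otimes\R)$ be its exponential, embedded diagonally. By reduction theory \cite{Bor}, there is a compact set $\Omega\subset G_\xi(\A)$ such that every measurable $\phi\ge0$ on the quotient satisfies
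\[
\int\phi\ll\int_{\mathfrak a}\ \sup_{\gamma\in e^{-\lambda}\Omega}\phi(\gamma)\ \delta(\lambda)\,d\lambda,
\qquad\text{where }\delta(\lambda)=\exp\Bigl(-n\sum_\beta\beta(\lambda)_+\Bigr).
\]
Let $\gamma\in e^{-\lambda}\Omega$. The vectors $x$ that contribute at $\gamma$ lie in a fixed lattice, which we may take to be a sum of lattices in the weight spaces. Their component of weight $a$ has size $O(Xe^{-a(\lambda)})$. Put $L=\log(c_1X)$ for a large constant $c_1$. Then this component vanishes if $a(\lambda)>L$, so $\lambda/L\in\Pi_x$.

The number of lattice points in this box is $\ll\exp(n\sum_a(L-a(\lambda))_+)$. Since $\sum_aa=0$, the product of this bound with $\delta(\lambda)$ is $\ll X^\nu\exp(-nL\,E(\lambda/L))$. If some irreducible vector contributes, then by Proposition \ref{prop:cusp} the product is
\begin{equation}\label{eq:major}
\ll X^\nu e^{-nc|\lambda|}.
\end{equation}
So $X^{-\nu}$ times the integrand of $\mathcal N(f,X)$ has an integrable majorant that does not depend on $X$. By dominated convergence and Fatou's lemma, it suffices to prove Parts 1 and 2 for a fixed $\gamma$, without the factor $2^m$.

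For fixed $\gamma$, Part 2 follows from Lemmas \ref{lem:basic}(1) and \ref{lem:sieve}(3). Approximation by Riemann sums, combined with the same sieve when $f_\p=\one_\p^\circ$, shows that the sum over all $x\in V_\xi(F)$ is $(\int f+o(1))X^\nu$. It remains to see that the unwanted vectors form a thin set. A vector with a marked class is the image of a rational point under one of finitely many maps $G\times B\to V$ of degree $4^g$. A vector with nongeneric invariants lifts to $V_\xi^{\rs}\times_B\mathfrak t/W'$ for some proper subgroup $W'\subset W$. This cover has degree greater than $1$, and it is geometrically irreducible because $G\times\mathfrak c$ dominates it. So Lemma \ref{lem:sieve}(2) applies.

For Part 3, fix a small $\eta>0$. If $|\lambda|\le\eta L$, all sides of the box exceed $X^{1/2}$, and by Lemma \ref{lem:sieve}(1) the bound \eqref{eq:major} holds with the weights included. If $|\lambda|>\eta L$, the factor $O_\varepsilon(X^\varepsilon)$ is absorbed by $e^{-nc|\lambda|/2}$.
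\end{proof}

\subsection{Orbital integrals}

For $x\in V_\xi(F_v)$ with invariants $b\in B^{\rs}(F_v)$ and class $c$, put $O(f_v;b,c)=\int_{G_\xi(F_v)}f_v(\gamma^{-1}x)\,d\gamma$. Define adelic orbital integrals in the same way. Unfolding gives
\begin{equation}\label{eq:unfold}
\mathcal N(f,X)=\sum_{b\in B^{\rs}(F)}\frac1{\#Z_b(F)}\sum_{c}O(f;X^{-1}\cdot b,c),
\end{equation}
where $c$ runs over the unmarked classes with image $\xi$. By (V1),
\begin{equation}\label{eq:weyl}
\int_{V_\xi(F_v)}f_v=\int_{B(F_v)}\frac1{\#Z_b(F_v)}\sum_{c\mapsto\xi_v}O(f_v;b,c)\,db .
\end{equation}
For $\p\nmid N$, call a local class \emph{integral} if it has a representative in $V(\OO_\p)$. Call it \emph{singular} if it has a representative in $V(\OO_\p)\setminus V^\circ(\OO_\p)$. The orbital integral of $\one_\p$ is at least $1$ on integral classes, and that of $\one_\p-\one_\p^\circ$ is at least $1$ on singular classes.

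\begin{lemma}\label{lem:orbital}
\begin{enumerate}
\item Given a compact subset of $B(F_v)$, there is a continuous compactly supported $f_v\ge0$ whose orbital integral is at least $1$ on every regular semisimple orbit above that subset.
\item For $\p\nmid N$ we have $O(\one_\p^\circ;b,c)\le16^g$. If $b\in B(\OO_\p)$ and $\ord_\p\Delta(b)\le1$, then $O(\one_\p^\circ;b,\cdot)$ is the indicator function of $U_\p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Galois cohomology over $F_v$ is finite, so there are finitely many $G_\xi(F_v)$-conjugacy classes of Cartan subspaces. The map $\pi$ is finite on each Cartan subspace. Hence all the orbits in Part 1 meet one compact set, and this gives Part 1.

The quantity $O(\one_\p^\circ;b,c)$ is the sum of the indices $[Z_G(x)(F_\p):Z_G(x)(\OO_\p)]\le4^g$ over the $G(\OO_\p)$-orbits of vectors $x\in V_b^\circ(\OO_\p)$ of class $c$. By (V4) and Hensel's lemma, such an orbit is determined by its reduction. The special fibre of $V_b^\circ$ is homogeneous with stabiliser of order at most $4^g$, so it has at most $4^g$ rational orbits. The last assertion follows from (V4).
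\end{proof}

\section{Discriminants with a large square factor}\label{s:tail}

\subsection{Constructing singular orbits}

\begin{lemma}\label{lem:coset}
Let $\p\nmid N$, and let $b\in B(\OO_\p)$ be nodal with $2\le\ord_\p\Delta(b)<\infty$. Then some coset of $\HH^1_\ur(F_\p,Z_b)$ consists of singular classes.
\end{lemma}
\begin{proof}
Lift $b$ to an integral point $t\in\mathfrak t(\bar F_\p)$. There is exactly one pair of roots $\pm\alpha$ for which $\alpha(t)$ is not a unit. Write $t=t_0+t_1$ with $t_1=\frac12\alpha(t)\alpha^\vee$. If a Galois element sends $t$ to $wt$ with $w\in W$, then $w\alpha=\pm\alpha$, and so it sends each $t_i$ to $wt_i$.

Let $\varpi$ be a uniformiser and $j=\lfloor\frac12\ord_\p\Delta(b)\rfloor\ge1$. After enlarging $N$, the residue field is so large that we can choose $u\in\OO_\p^\times$ for which every root other than $\pm\alpha$ is a unit at
\[
t'=t_0+u\varpi^{-j}t_1 .
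\]
Then $b'=\pi(t')$ lies in $B(\OO_\p)$ and satisfies $\ord_\p\Delta(b')\le1$.

The gradients $\nabla p_{d_i}\colon\h\to\h$ with respect to the Killing form are equivariant polynomial maps that preserve $\mathfrak t$ and $V$. On $\mathfrak t$, their determinant is a constant times the product of the positive roots. After enlarging $N$, they are integral and this constant is a unit. Write $t_0=\sum_ia_i\nabla p_{d_i}(t')$. The coefficients $a_i$ are Galois invariant, and by Cramer's rule they have valuation at least $-1/2$. So $a_i\in\OO_\p$. Define equivariant maps over $\OO_\p$ by
\[
\Psi_0=\sum_ia_i\nabla p_{d_i},\qquad\Psi(x)=\Psi_0(x)+u^{-1}\varpi^j\bigl(x-\Psi_0(x)\bigr).
\]
Then $\Psi_0(t')=t_0$ and $\Psi(t')=t$.

Over $F_\p$, the map $\Psi\colon V_{b'}\to V_b$ is an equivariant map of homogeneous spaces whose stabilisers have the same order. It is therefore an isomorphism. It identifies $Z_{b'}$ with $Z_b$, and it acts on classes as translation by the class of $\Psi(\kappa_{b'})$. By (V4) and Lemma \ref{lem:local}(1), the classes of the vectors $x\in V_{b'}(\OO_\p)$ fill out $\HH^1_\ur$. So the classes of the vectors $\Psi(x)\in V_b(\OO_\p)$ fill out a coset of $\HH^1_\ur$.

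Finally, $\Psi(x)\equiv\Psi_0(x)\pmod\p$. The vector $\Psi_0(x)$ is not regular, being geometrically conjugate to $t_0$ in $\h$. Since $V^\circ$ is open, the reduction of $\Psi_0(x)$ does not lie in $V^\circ$.
\end{proof}

\begin{proposition}\label{prop:switch}
Let $b\in B^{\rs}(F)$ be integral outside $S$ and nodal at every prime of $T(b)\setminus S$. Then some coset of $R_{b,S}$ in $\HH^1(F,Z_b)$ consists of classes that are integral outside $S$ and singular at every prime of $T(b)\setminus S$.
\end{proposition}
\begin{proof}
For $\p\in T(b)\setminus S$, let $\sigma_\p+\HH^1_\ur$ be a coset as in Lemma \ref{lem:coset}. For the other $\p\notin S$, put $\sigma_\p=0$. All these cosets consist of integral classes, and we need a global class that lies in each of them. By Poitou--Tate duality, such a class exists if $\sum_{\p\notin S}\langle\sigma_\p,c\rangle=0$ for every $c\in R_{b,S}$ that vanishes at all places of $S$.

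Choose a character of $\mu$ that is nontrivial on the subgroup $\mu_2$ of (V5). For every field $k\supset F$ it gives a map
\[
q'\colon\HH^1(k,Z_b)\to\HH^1(k,G)\to\HH^2(k,\mu)\to\operatorname{Br}(k).
\]
This is the connecting map of a central extension of $Z_b$ by $\mathbb G_m$ whose commutator is the Weil pairing. By Zarhin's formula \cite[\S2]{PR11}, the class $q'(c+c')-q'(c)-q'(c')$ is the cup product of $c$ and $c'$.

The map $q'$ vanishes on integral classes, since they have trivial image in $\HH^1(F_\p,G)$. So for $c$ as above and $\p\notin S$ we have $q'_\p(\sigma_\p+c)=q'_\p(\sigma_\p)=0$, whence $\langle\sigma_\p,c\rangle=-q'_\p(c)$. Also $q'_v(c)=0$ for $v\in S$. The required identity is now the reciprocity law for $q'(c)\in\operatorname{Br}(F)$.
\end{proof}

\subsection{A uniformity estimate}

Let $\mathcal B(X)\supset\cF(X)$ be the set of $b\in B^{\rs}(F)$ that are integral outside $S_0$ and satisfy $X^{-1}\cdot b\in\cK_{S_0}$. Fix $A\ge1$, and give $b$ the \emph{weight} $A^{\#T(b)}\#\Sel_2J_b$.

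\begin{theorem}\label{thm:tail}
The set $\mathcal B(X)$ has total weight $O(X^\nu)$. Given $\varepsilon>0$, each of the following subsets has weight at most $\varepsilon X^\nu$ for all large $X$:
\begin{enumerate}
\item the $b$ that are not generic;
\item the $b$ with $X^{-1}\cdot b\in\mathcal E$, where $S$ is fixed and $\mathcal E\subset\cK_S$ has boundary of measure zero and sufficiently small measure;
\item the $b$ for which $T(b)$ contains a prime of norm greater than $M$, where $M$ is sufficiently large.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $I_S(b)$ be the set of unmarked classes that are integral outside $S$. These classes have only finitely many images $\xi$. By Lemma \ref{lem:orbital}(1) and \eqref{eq:unfold}, the sum of $\#I_S(b)$ over $\mathcal B(X)$ is bounded term by term by a finite sum of quantities $\mathcal N(f,X)$ with $f_\p=\one_\p$.

The Selmer classes that vanish at the primes of $T(b)$ form a subgroup of index at most $4^{g\#T(b)}$. They are unramified outside $S_0$. They are also integral outside $S_0$, by (V4) and the integrality of $\kappa_b$. Hence
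\begin{equation}\label{eq:strict}
\#\Sel_2J_b\le4^{g\#T(b)}\min\bigl(2^{m-1}+\#I_{S_0}(b),\ \#R_{b,S}\bigr).
\end{equation}
The bound for the total weight now follows from Theorem \ref{thm:count}(3), and from Lemma \ref{lem:sieve}(1) applied to $B$.

Applying this bound with $2A$ in place of $A$, we see that the $b$ with $\#T(b)>t$ have weight $O(2^{-t}X^\nu)$. So we may fix $t$ and consider only the $b$ with $\#T(b)\le t$. Their weight is $O(1+\#I_{S_0}(b))$.

Part 1 now follows from Lemma \ref{lem:sieve}(2) and Theorem \ref{thm:count}(1). For Part 2, count lattice points in $B$, and apply Theorem \ref{thm:count}(1) to the product of $f$ with the indicator function of $\pi^{-1}(\mathcal E)$. The integral of this product tends to $0$ with the measure of $\mathcal E$, by \eqref{eq:weyl}.

For Part 3, let $S$ contain all primes up to a large bound. By Lemma \ref{lem:sieve}(3) and Theorem \ref{thm:count}(2), we may discard the $b$ whose reduction at some $\p\notin S$ lies outside $B^1$.

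Next suppose that $\#R_{b,S}<2^m$. By \eqref{eq:strict}, the weight of $b$ is bounded independently of $S$. Since $z_S<2^m$, fewer than $m$ places of $S$ have $Z_b(F_v)\ne0$. By Lemma \ref{lem:basic}, the density of such $b$ tends to $0$ as $S$ grows. So we may discard them too.

Now fix $S$, and take $M$ larger than the norms of its primes. Let $b$ be one of the remaining points, and suppose that $T(b)$ contains a prime $\p$ of norm greater than $M$. At least half of the coset in Proposition \ref{prop:switch} is unmarked. By \eqref{eq:strict}, the weight of $b$ is therefore at most a constant times the number of classes in $I_S(b)$ that are singular at $\p$. Theorem \ref{thm:count}(2) completes the proof.
\end{proof}

\section{The average size of the 2-Selmer group}\label{s:mean}

\subsection{Cells}\label{ss:cells}

The following data are locally constant in $b\in B^{\rs}(F_v)$: the module $Z_b$, the group $\HH^1(F_v,Z_b)$ with its map to $\HH^1(F_v,G)$, the form $q_v$, the subgroups $U_v^\chi$, and the marked classes. This is the usual consequence of the fact that smooth maps have local sections on $F_v$-points. At archimedean places the data are also preserved by positive scaling.

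A \emph{cell} is a product $\cW=\prod_{v\in S}\cW_v\subset\cK_S$ of small boxes, with closures in $B^{\rs}$, on which these data are constant. At finite places we also require $\ord_\p\Delta$ and the reduction of $b$ to be constant. A cell thus determines a quadratic space $\cH_S$, Lagrangians $U_S^\chi$, and a map $\F_2^{m-1}\to\cH_S$ whose image we denote by $\overline\cM$.

Let $\cF_\cW(X)$ be the set of generic $b\in\cF(X)$ with $X^{-1}\cdot b\in\cW$ and $T(b)\subset S$. Put
\[
\varrho_\p=\vol\{b\in B(\OO_\p)\mid\ord_\p\Delta(b)\le1\}=1+O(\Nm\p^{-2}).
\]
Counting lattice points and applying Theorem \ref{thm:tail} gives
\begin{equation}\label{eq:cellcount}
\#\cF_\cW(X)\sim X^\nu\vol(\cW)\prod_{\p\notin S}\varrho_\p .
\end{equation}
Given $\varepsilon>0$, take $S$ large, and take finitely many disjoint cells that cover all but a sufficiently small part of $\cK_S$. By Theorem \ref{thm:tail}, the $b\in\cF(X)$ that lie in none of the sets $\cF_\cW(X)$ have weight at most $\varepsilon X^\nu$ for large $X$.

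Consider a function of $b$ that is bounded by a multiple of the weight. Up to an arbitrarily small error, its average over $\cF(X)$ can therefore be computed in two stages. First choose a uniformly random point $\mathbf b\in\cK_S$. Then average over $\cF_\cW(X)$, where $\cW$ is the cell containing $\mathbf b$.

\subsection{Equidistribution}

\begin{theorem}\label{thm:equi}
Let $\cW$ be a cell and $u\in\cH_S$. Then
\[
\lim_{X\to\infty}\Avg_{b\in\cF_\cW(X)}\#\{c\in R_{b,S}\setminus\cM_b\mid c\mapsto u\}=
\begin{cases}2^m/z_S&\text{if }q(u)=0\text{ and }u\in\overline\cM^\perp,\\0&\text{otherwise.}\end{cases}
\]
\end{theorem}
\begin{proof}
Let $\Sigma$ be the set of $u$ whose image in $\prod_{v\in S}\HH^1(F_v,G)$ comes from a global class $\xi$ that is trivial outside $S$. The classes in $R_{b,S}$ are integral outside $S$, so the count is zero if $u\notin\Sigma$.

Let $u\in\Sigma$. Then $\xi$ is unique, by \S\ref{ss:inner}. For $v\in S$, take the function of Lemma \ref{lem:orbital}(1), divide it by its orbital integral, and restrict it to the vectors above $\cW_v$ that have class $u_v$. Call the result $f_v$. Its orbital integral is $1$ on the orbits of these vectors and $0$ on all others. For $\p\notin S$, put $f_\p=\one_\p^\circ$ if $\Nm\p>M$. If $\Nm\p\le M$, let $f_\p$ be the restriction of $\one^\circ_\p$ to the set $\ord_\p\Delta\le1$. By \eqref{eq:weyl} and Lemmas \ref{lem:orbital}(2) and \ref{lem:basic}(1),
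\[
\int f=\frac{\vol(\cW)}{z_S}\prod_{\p\notin S,\ \Nm\p\le M}\varrho_\p\prod_{\p\notin S,\ \Nm\p>M}\bigl(1+O(\Nm\p^{-2})\bigr).
\]
In \eqref{eq:unfold}, the generic $b$ with $T(b)\subset S$ contribute exactly the number of pairs $(b,c)$ that we wish to count. The nongeneric $b$ contribute $o(X^\nu)$. For any other $b$ that contributes, $T(b)$ contains a prime of norm greater than $M$. By Lemma \ref{lem:orbital}(2), its contribution is $O_S(A^{\#T(b)}\#\Sel_2J_b)$ for some $A$ depending only on $g$. Let $X\to\infty$ and then $M\to\infty$. Theorems \ref{thm:count} and \ref{thm:tail} and formula \eqref{eq:cellcount} show that the limit is $2^m/z_S$.

It remains to show that $\Sigma$ equals $\Sigma'=\{u\in\overline\cM^\perp\mid q(u)=0\}$. By what we have just proved, each $u\in\Sigma$ lies in the image of some $R_{b,S}$. This image is a Lagrangian containing $\overline\cM$, so $\Sigma\subset\Sigma'$. We now compare cardinalities.

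The order of $R_{b,S}$ is $z_S$ times the order of the kernel of $R_{b,S}\to\cH_S$. Averaging this identity and using $0\in\Sigma$, we get
\[
2^{m-1}+\frac{2^m\#\Sigma}{z_S}=z_S\Bigl(\frac{2^{m-1}}{\#\overline\cM}+\frac{2^m}{z_S}\Bigr).
\]
Since $\#\cH_S=z_S^2$, this says that $\#\Sigma=\frac12(\#\overline\cM^\perp+z_S)$. On the other hand, $\overline\cM^\perp$ contains the Lagrangian $U_S$, and $e^{2\pi iq}$ sums to zero on every nontrivial coset of $U_S$. Therefore
\[
\#\Sigma'\le\sum_{u\in\overline\cM^\perp}\frac{1+\cos2\pi q(u)}2=\frac{\#\overline\cM^\perp+z_S}2=\#\Sigma .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:mean}}

Let $U\subset\cH_S$ be any Lagrangian and let $b\in\cF_\cW(X)$. Write $\Sel_U(b)$ for the inverse image of $U$ in $R_{b,S}$, and $s(b,U)$ for its dimension modulo marked classes. If $\chi$ is unramified outside $S$, then $\Sel_2J_b^\chi=\Sel_{U_S^\chi}(b)$ by Lemma \ref{lem:local}(1).

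\begin{corollary}\label{cor:three}
For every cell and every Lagrangian $U$, the average of $2^{s(b,U)}$ over $\cF_\cW(X)$ tends to $3$.
\end{corollary}
\begin{proof}
The number $a$ of marked classes in $\Sel_U(b)$ is constant on the cell. The annihilator of $U\cap\overline\cM^\perp$ is $U+\overline\cM$, so $U\cap\overline\cM^\perp$ has order $az_S/2^{m-1}$. By Theorem \ref{thm:equi}, the average number of unmarked classes in $\Sel_U(b)$ tends to $2a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
The local conditions for $J_b$ and $J_b^\chi$ differ only at $S_0$, at $T(b)$, and at the primes that ramify in $\chi$. So $\#\Sel_2J_b^\chi\ll_\chi16^{g\#T(b)}\#\Sel_2J_b$. By \S\ref{ss:cells} we may compute the average cell by cell, and there Corollary \ref{cor:three} applies. For trivial $\chi$ and generic $b$ we have $\#\Sel_2J_b=2^{m-1}2^{s(b,\chi)}$, which gives the last assertion.
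\end{proof}

\section{The distribution of the 2-Selmer group}\label{s:dist}

\subsection{A random walk on Lagrangians}

Fix a cell $\cW$. Call two Lagrangians $U,U'\subset\cH_S$ \emph{adjacent} if $U\cap U'$ has index $2$ in $U$.

\begin{lemma}\label{lem:step}
Let $b\in\cF_\cW(X)$.
\begin{enumerate}
\item Let $U$ and $U'$ be adjacent, and let $\psi\colon U\to\{\pm1\}$ be the character with kernel $U\cap U'$. Then $U$ and $\psi$ determine $U'$. The difference $\dim\Sel_{U'}(b)-\dim\Sel_U(b)$ is $1$ if $\psi$ is trivial on $\Sel_U(b)$, and $-1$ otherwise.
\item For any two Lagrangians $U$ and $U'$, this difference is congruent to $\dim U/(U\cap U')$ modulo $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In Part 1, the quotient $(U+U')/(U\cap U')$ is a hyperbolic plane, and its only Lagrangians are the images of $U$ and $U'$. The image of $R_{b,S}$ in $\cH_S$ is Lagrangian, so it induces one of these two lines. This gives Part 1. For Part 2, take $u\in U'\setminus U$. Then $(U\cap u^\perp)+\F_2u$ is a Lagrangian adjacent to $U$, and its intersection with $U'$ has dimension $\dim(U\cap U')+1$. Conclude by induction.
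\end{proof}

Let $Q$ be the Markov operator on functions on $\Z_{\ge0}$ given by
\[
Q\varphi(s)=2^{-s}\varphi(s+1)+(1-2^{-s})\varphi(s-1),\qquad\varphi(-1):=0 .
\]
The chain is irreducible of period $2$, and it is reversible with respect to $\PR$. Define functions $\varphi_j$, bounded by $1$ in absolute value, by the identity
\begin{equation}\label{eq:split}
1_{s=j}-\PR(j)=\varphi_j(s)+(-1)^j\PR(j)(-1)^s .
\end{equation}
The convergence theorem for periodic chains says that $Q^k\varphi_j(s)\to0$ as $k\to\infty$, for each $s$. Hence
\[
\eta_j(k)=\inf_{t\ge1}\Bigl(3\cdot2^{-t}+\max_{s<t}|Q^k\varphi_j(s)|\Bigr)
\]
tends to $0$ as $k\to\infty$. It is essential that the bound in the next proposition does not depend on $F$, $S$ or $\cW$.

\begin{proposition}\label{prop:walk}
Let $U^0,\dots,U^k$ be random Lagrangians of $\cH_S$, with any joint law. For $1\le i\le k$, let $\cG_i$ be an event on which $U^{i-1}$ and $U^i$ are adjacent and have the same intersection with $\overline\cM$. Put
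\[
\vartheta_i=\sum_U\max_{U'}\Pr(\cG_i,\ U^{i-1}=U,\ U^i=U').
\]
Then
\[
\limsup_{X\to\infty}\Bigl|\E\Avg_{b\in\cF_\cW(X)}\varphi_j(s(b,U^k))\Bigr|\le\eta_j(k)+\sum_{i=1}^k\Bigl(2^{m+1}\sqrt{\vartheta_i}+2\Pr(\text{not }\cG_i)\Bigr).
\]
\end{proposition}
Thus $\vartheta_i$ is the best chance that $\cG_i$ holds and that one guesses $U^i$ correctly from $U^{i-1}$.
\begin{proof}
Write $s_i=s(b,U^i)$, and let $\varphi$ be any function with $|\varphi|\le1$. On $\cG_i$, the character $\psi$ of Lemma \ref{lem:step} is trivial on the marked classes in $\Sel_{U^{i-1}}(b)$, and $s_i=s_{i-1}\pm1$. By orthogonality of characters,
\[
1_{s_i=s_{i-1}+1}=2^{-s_{i-1}}+\frac1{\#\Sel_{U^{i-1}}(b)}\sum_{c\in\Sel_{U^{i-1}}(b)\setminus\cM_b}\psi(c).
\]
Condition on $U^{i-1}=U$, and let $p(\psi)$ be the conditional probability that $\cG_i$ holds with character $\psi$. For each $b$, the conditional expectation of $1_{\cG_i}\cdot(\varphi(s_i)-Q\varphi(s_{i-1}))$ has absolute value at most
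\[
2\sum_{c\in\Sel_U(b)\setminus\cM_b}\Bigl|\sum_\psi p(\psi)\psi(c)\Bigr| .
\]
We average over $b$ and let $X\to\infty$. By Theorem \ref{thm:equi}, the Cauchy--Schwarz inequality and Parseval's identity, the limit is at most
\[
2^{m+1}\Avg_{u\in U}\Bigl|\sum_\psi p(\psi)\psi(u)\Bigr|\le2^{m+1}\Bigl(\sum_\psi p(\psi)^2\Bigr)^{1/2}\le2^{m+1}\max_\psi p(\psi)^{1/2}.
\]
Averaging over $U$ and using Jensen's inequality, we obtain
\[
\limsup_{X\to\infty}\Bigl|\E\Avg_b\bigl(\varphi(s_i)-Q\varphi(s_{i-1})\bigr)\Bigr|\le2^{m+1}\sqrt{\vartheta_i}+2\Pr(\text{not }\cG_i).
\]
Apply this with $\varphi=Q^{k-i}\varphi_j$ and sum over $i$. What remains is the average of $Q^k\varphi_j(s_0)$. By Corollary \ref{cor:three} and Markov's inequality, its absolute value has upper limit at most $\eta_j(k)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dist}}

Fix $j$ and $\varepsilon>0$. Let $\cD\subset\cX(D)$ be any subset with $\#\cD\ge\varepsilon\#\cX(D)$. We shall prove that, for $\varphi=\varphi_j$ and for $\varphi(s)=(-1)^s$,
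\begin{equation}\label{eq:goal}
\limsup_{X\to\infty}\Bigl|\Avg_{\chi\in\cD}\ \Avg_{b\in\cF(X)}\varphi(s(b,\chi))\Bigr|\longrightarrow0\quad\text{as }D\to\infty,\text{ uniformly in }\cD.
\end{equation}
This implies the theorem. Indeed, for each $D$ there are only finitely many sets $\cD$. So by \eqref{eq:split}, if $D$ and then $X$ are large, each of the two sets of $\chi$ on which $\pm(\PR^\chi_X(j)-\PR(j))>\varepsilon$ has density less than $\varepsilon$. Since $\PR^\chi_X$ and $\PR$ are probability measures, convergence for each $j$ implies convergence in $\ell^1$.

\medskip\noindent\emph{The set-up.}
Let $S$ contain all primes of norm at most $D$, and decompose into cells as in \S\ref{ss:cells}, with an error that tends to $0$ as $D\to\infty$. Choose $\mathbf b\in\cK_S$ and $\chi\in\cD$ uniformly and independently. We say that an event is \emph{likely} if its probability tends to $1$ as $D\to\infty$, uniformly in $\cD$. Call a prime \emph{big} if its norm exceeds $(\log D)^3$.

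We have $\#\cX(D)\asymp D$ by \cite{DW}, and each ideal is the conductor of $O(1)$ quadratic characters. The Tur\'an--Kubilius inequality for ideals therefore shows that the number of big primes that ramify in $\chi$ tends to infinity in probability. Moreover, two independent choices of $\chi$ share a big ramified prime with probability $O_\varepsilon((\log D)^{-3})$.

\medskip\noindent\emph{The function $\varphi_j$.}
Fix $k$. Let $S_1$ consist of $S_0$ and the primes of norm at most $\log\log D$. The following two events are likely:
\begin{itemize}
\item[(i)] $\ord_\p\Delta(\mathbf b)\le1$ for all $\p\in S\setminus S_1$;
\item[(ii)] for each type, more than $k$ big primes ramify in $\chi$ and are good for $\mathbf b$ with that type.
\end{itemize}
For (i) this is the convergence of $\sum\Nm\p^{-2}$. For (ii) it follows from Lemma \ref{lem:basic}(3) and the independence of the components $\mathbf b_\p$.

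Fix $\mathbf b$ satisfying (i). Call a prime \emph{eligible} if it is big, it is good for $\mathbf b$, and $\#U_\p=2$. Fix an ordering of the primes. If (ii) holds, let $\p_1,\dots,\p_k$ be the first $k$ eligible primes that ramify in $\chi$. They exist by Lemma \ref{lem:basic}(2). Define $U^i$ by starting from $U_S^\chi$ and replacing $U_\p^\chi$ by $U_\p$ at $\p_{i+1},\dots,\p_k$. If (ii) fails, put $U^i=U_S^\chi$ for all $i$. In both cases $U^k=U_S^\chi$.

We claim that each $\cG_i$ may be taken to be the event (ii). The Lagrangians $U^{i-1}$ and $U^i$ are adjacent by Lemma \ref{lem:local}(2). A marked class that vanishes at $\p_i$ lies in both of them or in neither. Now consider a marked class that does not vanish at $\p_i$. By (ii), there is a ramified prime $\p\notin\{\p_1,\dots,\p_k\}$ of the same type as $\p_i$. The class is a nonzero element of $U_\p$, so it does not lie in $U_\p^\chi$. Hence it lies in neither Lagrangian, and the claim follows.

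To bound $\vartheta_i$, let $\mathfrak n$ be the product of the primes outside $S_1\cup\{\p_i\}$ that ramify in $\chi$. Attach to $\chi$ the datum consisting of $\mathfrak n$ and the local characters $\chi_v$ for $v\in S_1$ and for $v\mid\mathfrak n$. The number of possible data is
\[
\ll4^{\#S_1}\sum_{\Nm\mathfrak n\le D/(\log D)^3}2^{\omega(\mathfrak n)}\ll\frac D{\log D}.
\]
The datum determines $\p_{i+1},\dots,\p_k$, which are the eligible divisors of $\mathfrak n$ in positions $i,\dots,k-1$. By (i) and Lemma \ref{lem:local}(1), it therefore determines $U^{i-1}$. A guess for $U^i$ then determines $\p_i$. The datum and $\p_i$ together determine $\chi$ up to a character that is unramified at all finite primes. So any rule for guessing $U^i$ from $U^{i-1}$ succeeds for $O(1)$ characters per datum. This gives $\vartheta_i\ll_\varepsilon1/\log D$.

We apply Proposition \ref{prop:walk} in each cell and average over $\mathbf b$. The left side of \eqref{eq:goal} is then at most $\eta_j(k)+o(1)$ as $D\to\infty$. Since $k$ is arbitrary, \eqref{eq:goal} holds for $\varphi_j$.

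\medskip\noindent\emph{The parity.}
Let $\cM^\chi\subset\F_2^{m-1}$ be the inverse image of $U_S^\chi$. By Lemma \ref{lem:step}(2),
\[
(-1)^{s(b,\chi)}=(-1)^{\dim\Sel_2J_b}\,\Xi(\mathbf b,\chi),\qquad
\Xi(\mathbf b,\chi)=(-1)^{\dim\cM^\chi}\prod_{v\in S}(-1)^{\dim U_v/(U_v\cap U_v^\chi)} .
\]
The first factor does not depend on $\chi$. So it suffices to show that $\E_{\mathbf b}|\E_\chi\Xi|\to0$.

By M\"obius inversion, $(-1)^{\dim\cM^\chi}$ is a fixed linear combination of the indicator functions of the conditions $\cM'\subset\cM^\chi$, where $\cM'$ runs over the subgroups of $\F_2^{m-1}$. Each of these indicator functions is a product of local ones. We may therefore replace $\Xi$ by a product $\prod_v\epsilon_v(\mathbf b_v,\chi_v)$, where $\epsilon_v$ equals $(-1)^{\dim U_v/(U_v\cap U_v^\chi)}$ if $\cM'$ maps into $U_v^\chi$, and $0$ otherwise. With the archimedean places treated as a single factor,
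\[
\E_{\mathbf b}\Bigl|\E_\chi\prod_v\epsilon_v\Bigr|^2=\E_{\chi,\chi'}\prod_v\E_{\mathbf b_v}\bigl(\epsilon_v(\mathbf b_v,\chi_v)\,\epsilon_v(\mathbf b_v,\chi'_v)\bigr).
\]
Every factor on the right has absolute value at most $1$. Let $\p$ be a big prime that ramifies in $\chi$ but not in $\chi'$. By Lemma \ref{lem:local}, the integrand at $\p$ equals $1$ if $\p$ is good with $\#U_\p=1$, and it is at most $0$ if $\p$ is good with $\#U_\p=2$. By Lemma \ref{lem:basic}, the factor at $\p$ therefore has absolute value at most $1-1/(2\#W)$. The number of such primes tends to infinity in probability. This proves \eqref{eq:goal} for $(-1)^s$, and completes the proof of Theorem \ref{thm:dist}.\qed

\subsection{Proof of Theorem \ref{thm:tower}}\label{ss:unram}

We prove Part 1 for every large family with the following property. For each $\p\nmid N$, the set $\cK_\p$, after scaling by a square in $F_\p^\times$, is contained in $B(\OO_\p)$ and contains every $b\in B(\OO_\p)$ with $\ord_\p\Delta(b)\le2$. Scaling by a square does not change the curves, and we suppress it from the notation.

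Let $F_0$ be the given number field. Choose a prime $\p_0\nmid N$ of $F_0$ such that $B^1\setminus B^{\rs}$ has a point over its residue field. Let $F_1/F_0$ be an extension of large degree $t$ in which $\p_0$ splits completely, into primes $\p_1,\dots,\p_t$. Choose $M$ larger than $N$ and $\Nm\p_0$, and so large that $[F_1:\Q]/M$ is small.

By weak approximation, choose $a_1,\dots,a_t\in F_1^\times$ as follows. The element $a_l$ is a nonsquare unit at $\p_l$. It is a square at every other place that is archimedean or has residue characteristic at most $M$. Let $F/F_1$ be a quadratic extension that ramifies at every $\p_l$ and at every prime where some $a_l$ has odd valuation.

As in genus theory, the character $\chi_l$ of $F(\sqrt{a_l})/F$ lies in $\Gamma_F$, because $a_l$ has even valuation everywhere in $F$ and is a square above $2$ and $\infty$. Among the places of $F$ that are archimedean or have residue characteristic at most $M$, the character $\chi_l$ is nontrivial exactly at the prime $\mathfrak P_l$ above $\p_l$.

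Choose $\mathbf b\in\cK_S$ at random as in \S\ref{ss:cells}, where $S$ contains all of these places. Outside an event of probability $O_{\mathsf D}([F:\Q]/M)$, no prime of residue characteristic greater than $M$ has $\ord\Delta(\mathbf b)\ge2$. Let $I$ be the set of $l$ such that $\mathbf b$ is nodal at $\mathfrak P_l$ with $\ord_{\mathfrak P_l}\Delta=2$. The events $l\in I$ are independent, and their probabilities are at least some $\rho>0$ that depends only on $\mathsf D$ and $\Nm\p_0$. So $\#I\ge\rho t/2$ outside an event whose probability tends to $0$ as $t\to\infty$.

Fix $\mathbf b$ outside these two events, and let $l\in I$ and $\chi\in\Gamma_F$. By Parts 1 and 3 of Lemma \ref{lem:local}, the Lagrangians $U_S^\chi$ and $U_S^{\chi\chi_l}$ differ only at $\mathfrak P_l$. They are adjacent, and they have the same intersection with $\overline\cM$. In particular $s(b,\chi)$ and $s(b,\chi\chi_l)$ have opposite parity, so $(-1)^{s(b,\chi)}$ has mean zero on $\Gamma_F$.

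Now choose $\chi\in\Gamma_F$ and $l_1,\dots,l_k\in I$ uniformly and independently. Let $U^i$ be the Lagrangian attached to $\chi\chi_{l_1}\cdots\chi_{l_i}$. This character is again uniformly distributed on $\Gamma_F$. Proposition \ref{prop:walk} applies with every $\cG_i$ certain and with $\vartheta_i=1/\#I$. It bounds the limiting average of $\varphi_j$ by
\[
\eta_j(k)+2^{m+1}k\sqrt{2/(\rho t)} .
\]
Choose first $k$, then $t$, then $M$ large. By \eqref{eq:split}, the probabilities of any given finite set of values $j$ are then as close as we like to those of $\PR$. This proves Part 1.

For Part 2, the isomorphism classes of odd hyperelliptic curves, with their marked point, are the orbits on $B^{\rs}(F)$ of scaling by squares. Let $\mathfrak a(b)=\prod_\p\p^{n_\p}$, where $n_\p$ is the largest integer such that $\varpi_\p^{-2n_\p}\cdot b$ is integral at $\p$. The height is the usual one on a weighted projective space:
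\[
\operatorname{ht}(b)=\Nm\mathfrak a(b)^{-2}\prod_{v\mid\infty}\max_i|p_i(b)|_v^{1/i},
\]
with normalised absolute values.

Require $\mathfrak a(b)$ to lie in a fixed set of representatives for the class group. Require also that the archimedean components of $b$ lie in a standard fundamental domain for the units modulo torsion. The curves of height less than $X^n$ are then parametrised by finitely many large families of the kind treated above. Outside a set of density zero, each curve occurs the same number of times.

If $\chi\in\Gamma_F$ corresponds to $F(\sqrt a)$, then $a\OO_F$ is the square of an ideal, and so $\operatorname{ht}(a\cdot b)=\operatorname{ht}(b)$. The curve $C_{a\cdot b}$ is the twist of $C_b$ by $\chi$. Thus $\Gamma_F$ permutes the curves of bounded height, and averaging over $\Gamma_F$ does not change the distribution of their Selmer ranks. Part 2 follows.\qed

\end{document}
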